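# Cutoff and shock diffusion for the open asymmetric exclusion process

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the asymmetric simple exclusion process on $N$ sites with two reservoirs and five general rates. Outside the closed maximal current phase, we find the limit of its total variation distance to stationarity. Our first result concerns the low and high density phases: there is cutoff at an explicit time of order $N$, with window $\sqrt N$ and a Gaussian profile. Cutoff was conjectured by Gantert, Nestoridi and Schmid. Our second result concerns the coexistence line: on the time scale $N^2$ the shock converges to reflected Brownian motion, and the distance to stationarity converges to that of this diffusion. Both results come from a minimum principle for height functions.

## 1. Introduction

### 1.1. The exclusion process with two reservoirs

The open ASEP is a Markov chain $\eta(t)\in\{0,1\}^N$. Particles jump to vacant neighboring sites, at rate $1$ to the right and at rate $q\in[0,1)$ to the left. At site $1$ they enter at rate $\alpha>0$ and leave at rate $\gamma\ge0$. At site $N$ they leave at rate $\beta>0$ and enter at rate $\delta\ge0$. The case $q=\gamma=\delta=0$ is the open TASEP. Let $\pi_N$ be the stationary law, and set
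$$d_N(t)=\max_\eta\|\mathbb P_\eta(\eta(t)\in\cdot)-\pi_N\|_{TV}.$$

For $0<\sigma<1$ put
$$j(\sigma)=(1-q)\sigma(1-\sigma),\qquad v(\sigma)=j(\sigma)|1-2\sigma|,$$
$$a(\sigma)=\frac{j(\sigma)+\gamma\sigma}{1-\sigma},\qquad b(\sigma)=\frac{j(\sigma)+\delta(1-\sigma)}{\sigma}.$$
The function $a$ is increasing and $b$ is decreasing. When $(\alpha,\beta)=(a(\sigma),b(\sigma))$, the Bernoulli product measure of density $\sigma$ is stationary and carries the current $j(\sigma)$. For general rates define
$$\lambda=\max\{\sigma\le\tfrac12:a(\sigma)\le\alpha\},\qquad \rho=\min\{\sigma\ge\tfrac12:b(\sigma)\le\beta\}.$$
The *low density phase* is $\lambda+\rho<1$, the *high density phase* is $\lambda+\rho>1$, and the *coexistence line* is $\lambda+\rho=1$, $\lambda<1/2$. The remaining case $\lambda=\rho=1/2$ is the closed maximal current phase, which we do not treat.

Reflecting space and exchanging particles with holes replaces $(\lambda,\rho)$ by $(1-\rho,1-\lambda)$. It therefore suffices to state the first result for low density.

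### 1.2. First result: cutoff with a Gaussian profile

**Theorem 1.1.** *Assume $\lambda+\rho<1$, and put*
$$c=(1-q)(1-2\lambda),\qquad \tau_*=\frac{1-2\lambda}{j(\rho)-j(\lambda)},\qquad \kappa=\frac{\sqrt{v(\rho)\tau_*+v(\lambda)(\tau_*-2/c)}}{j(\rho)-j(\lambda)}.$$
*Then for every $\theta\in\mathbb R$,*
$$\lim_{N\to\infty}d_N\big(\tau_*N+\theta\kappa\sqrt N\big)=\frac1{\sqrt{2\pi}}\int_\theta^\infty e^{-y^2/2}\,dy.$$

Note that $\tau_*\ge4/c$, so $\kappa>0$. The cutoff is already visible on finitely many sites near the boundary. Consider the process on the half-line $(-\infty,N]$ with the given right reservoir, started full. Let $\mu$ be its large time limit law, seen from the boundary. This limit exists by monotonicity.

**Corollary 1.2.** *Assume $\lambda+\rho<1$ and start from the full configuration. If $0<\tau<\tau_*$, the law of $(\eta_N,\eta_{N-1},\dots)$ at time $\tau N$ converges to $\mu$. If $\tau>\tau_*$, it has the same limits as under $\pi_N$.*

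### 1.3. Second result: diffusion of the shock on the coexistence line

Write $|\eta|$ for the number of particles, and set
$$X(t)=\frac{\rho N-|\eta(t)|}{(\rho-\lambda)N},\qquad \mathsf D=\frac{j(\lambda)}{1-2\lambda}.$$
If the density is $\lambda$ to the left of a shock and $\rho$ to its right, then $X$ is the rescaled position of the shock.

**Theorem 1.3.** *Assume $\lambda+\rho=1$ and $\lambda<1/2$.*

(i) *There is a constant $C$ such that the following holds with $t_0=CN$, for arbitrary initial laws. Along any subsequence on which $X(t_0)$ converges in law, the process $(X(t_0+\tau N^2))_{\tau\ge0}$ converges in law, locally uniformly, to reflected Brownian motion on $[0,1]$ with generator $\mathsf D\,\partial_x^2$.*

(ii) *For every $\tau>0$,*
$$\lim_{N\to\infty}d_N(\tau N^2)=\int_0^1\Big|\sum_{k\ge1}e^{-\mathsf D\pi^2k^2\tau}\cos(\pi ky)\Big|\,dy.$$

**Remark 1.4.** In particular, the mixing time on the coexistence line has order $N^2$ and there is no cutoff. The proof also gives a pathwise description. Outside a window of width $O(\log^2N)$, the process coincides with one stationary Bernoulli process on the left and with another on the right.

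### 1.4. Motivation and earlier work: how one boundary reaches the other

Bryc and Wang (2023) use random Motzkin paths to describe the stationary open TASEP near its left end, for $\alpha>1/2$ and $\alpha+\beta>1$. They obtain a discrete Bessel chain when $\beta\ge1/2$, and a chain depending on $\beta$ when $\beta<1/2$. These represent the half-line stationary measures of Liggett (1975). Thus in the high density phase the distant reservoir determines the local law, and we ask how this influence is established in time. After reflection, Corollary 1.2 gives the answer for the process started empty. One sees the Bessel law until the cutoff time, and the $\beta$-dependent law afterwards.

Gantert, Nestoridi and Schmid (2023) proved that the mixing time has order $N$ in the low and high density phases, and conjectured cutoff. For TASEP, Elboim and Schmid (2024) proved cutoff in these phases, and mixing in order $N^2$ without cutoff on the coexistence line. They use last passage percolation, which requires total asymmetry. For ASEP on a closed segment, cutoff and its profile are due to Labbé and Lacoin (2019) and Bufetov and Nejjar (2022). He and Schmid (2023) found the profile with one open end. For the maximal current phase and the triple point, see Schmid (2023) and Ferrari and Schmid (2025). To our knowledge, both profiles above are new even for TASEP.

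Theorem 1.3 confirms the domain wall picture of Kolomeisky et al. (1998); compare the Bethe ansatz computation of the spectral gap by de Gier and Essler (2005). For special rates, shocks perform exact random walks (Schütz, 2023). The stationary measure on the coexistence line is studied by Wang, Wesołowski and Yang (2024) and by Schmid and Yang (2026).

Our main tool rests on an idea of Ferrari, Kipnis and Saada (1991): the order among second class particles is controlled by a blocking measure. This idea is also central to Balázs and Seppäläinen (2010), and was used with open boundaries by Gantert, Nestoridi and Schmid. We turn it into a comparison principle that allows random boundary data. The transport of fluctuations along characteristics goes back to Ferrari and Fontes (1994). The only integrable input is a one-point tail bound on $\mathbb Z$, recalled in the Appendix.

Section 2 contains the comparison principle and Section 3 treats boundary currents. The two theorems are proved in Sections 4 and 5.

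## 2. A minimum principle

A *system* is an open ASEP with the given $q,\gamma,\delta$, and with rates $(\alpha',\beta')$ that may differ from $(\alpha,\beta)$. We allow $\alpha'=\infty$, meaning that site $1$ is refilled at once. All systems use the same Poisson clocks in the bulk. The boundary clocks are nested, so a larger rate only adds rings.

A *height function* of a system is an integer-valued function $H(t,x)$, $0\le x\le N$, such that
$$H(t,x-1)-H(t,x)=\eta_x(t)$$
and $H(t,x)-H(0,x)$ is the net flow from $x$ to $x+1$. It is unique up to an additive constant. We use two forms of attractiveness.

**(M1)** If $\alpha'\le\alpha''$ and $\beta'\ge\beta''$, the order $\eta'\le\eta''$ is preserved.

**(M2)** If $\alpha'\le\alpha''$ and $\beta'\le\beta''$, the order $H'\le H''$ is preserved. The condition on a reservoir can be dropped if $H'\le H''$ is known to hold at that end at all times considered.

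To check (M2), note that where two ordered heights touch, a ring that raises the lower one also raises the upper one. The same reasoning applies to rings that lower the upper one.

An event holds *with overwhelming probability* (w.o.p.) if its probability is $1-O(N^{-p})$ for every $p$. It holds *with high probability* (w.h.p.) if its probability tends to one. All times below are at most $N^3$, and
$$K=\lceil\log^2N\rceil.$$
W.o.p., in any time interval of length $t$, no bond rings more than $C(t+K)$ times and no chain of successive rings travels farther than $C(t+K)$. We call the second fact *finite speed*.

The *$\sigma$-system* has rates $(a(\sigma),b(\sigma))$. We write $\eta^\sigma,H^\sigma$ for its stationary version. The initial states are coupled to increase with $\sigma$, so the $\eta^\sigma$ are ordered at all times.

**Lemma 2.1.** *Fix $\varepsilon>0$ and let $\sigma=\sigma_N$ stay in a compact subset of $(0,1)$. W.o.p., for all $s,t,x,y$,*
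$$|H^\sigma(t,x)-H^\sigma(s,y)-j(\sigma)(t-s)+\sigma(x-y)|\le N^\varepsilon(1+|t-s|+|x-y|)^{1/2}.$$

*Proof.* Hoeffding's inequality handles increments in space. For integer $t\ge1$, view $J=H^\sigma(t,x)-H^\sigma(0,x)$ as a function of the initial occupation variables and of the clocks in $t$ unit time intervals.

By (M2), resampling one interval changes $J$ by at most the sum, over the two samples, of the largest number of rings on a bond. This has $L^p$ norm $O(\log N)$. Resampling the initial state at $y$ changes $J$ by at most one. If $|x-y|\ge Ct$, the probability of any change is exponentially small in $|x-y|$.

Burkholder's inequality gives $\|J-j(\sigma)t\|_p\le C_p\sqrt t\log N$ for all $p$. Now take a union bound over integer times, and use the bound on the number of rings between them. ∎

The minimum of two height functions does not follow the ASEP dynamics. If the configurations are ordered, it can nevertheless serve as a lower barrier.

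**Proposition 2.2 (minimum principle).** *Let $\eta^-\le\eta^+$ be systems with heights $H^-,H^+$. W.o.p. the following holds for all $t$, all integers $|A|,|B|\le N^4$, and every system with height $H$. Put*
$$G^-=H^--A,\qquad G^+=H^+-B,\qquad G=G^-\wedge G^+.$$
*Suppose that $H\ge G$ at time $0$, and that at each end one of these conditions holds throughout $[0,t]$:*

(a) *$H\ge G$ at that end;*

(b) *the three systems have the same reservoir there;*

(c) *$H$ has the same reservoir as one of $G^\pm$, and that one lies at least $K+1$ below the other at this end.*

*Then $H(t,\cdot)\ge G(t,\cdot)-K$ everywhere, and $H(t,x)\ge G(t,x)$ wherever $|G^-(t,x)-G^+(t,x)|\ge K$.*

*Proof.* By a union bound we may fix $A,B$. Let $D=G^--G^+$. A *discrepancy* is a site $x$ with $\eta^+_x=1$ and $\eta^-_x=0$. Give it the label $D(t,x)$. The labels are consecutive integers in spatial order, and a discrepancy keeps its label when it moves.

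Give every $k\in\mathbb Z$ a color $\xi_k$, initially $\mathbf 1_{k\ge1}$. While labels $k,k+1$ occupy adjacent sites, let the clocks of that bond act on $(\xi_k,\xi_{k+1})$ by the exclusion rule. Colors change in no other way. Define
$$h_k=\sum_{i\le k}\xi_i,\qquad H^*(t,x)=G^-(t,x)-h_{D(t,x)}(t).$$
The configuration of $H^*$ consists of $\eta^-$ and the discrepancies of color $1$. Inspecting the two sites of a bond shows that $H^*$ obeys the bulk clocks. It also obeys any reservoir common to $\eta^-$ and $\eta^+$. Since $h_k\ge\max(k,0)$, we have $H^*\le G$.

Rings between two discrepancies do not affect $(\eta^-,\eta^+)$, so they can be generated by independent clocks. Given the trajectory of the pair, $\xi$ is therefore an ASEP whose bonds are switched on and off on a deterministic schedule.

The dynamics of each bond preserves the blocking measure, which has weights $q^{\sum_k(h_k-\max(k,0))}$. This is the measure on integer partitions with weight $q^{\rm size}$. Under it the event
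$$\{h_{-K}>0\}\cup\{h_K>K\}$$
has probability $O(q^K)$ and is entered at rate $O(q^K)$. Our process $h$ starts from the minimal state, so it stays below a stationary copy. Hence w.o.p. it never enters this event.

It follows that $H^*\ge G-K$, and that $H^*=G$ wherever $|D|\ge K$. In case (c), this shows that $H^*$ obeys the reservoir of $H$. In all three cases (M2) now gives $H\ge H^*$. ∎

**Remark 2.3.** If $q=0$ the colors never change, and the conclusion holds with $K=0$. Under (a), the proof also applies on a half-line, and to restrictions of ASEP on $\mathbb Z$.

## 3. Currents at the boundary

For $|w|\le1-q$ let
$$\Lambda(w)=\max_\sigma\big(j(\sigma)-\sigma w\big)=\frac{(1-q-w)^2}{4(1-q)}.$$
The following lemma is proved in the Appendix.

**Lemma 3.1.** *Fix $C$, and fix $w$ with $0<|w|<1-q$.*

(i) *Given $s,x,y$ with $t=s+(x-y)/w\ge s$, w.o.p. every system satisfies*
$$H(t,x)-H(s,y)\le(t-s)\Lambda(w)+N^{0.35}.$$

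(ii) *Given $t\le CN$ and $x\in\{0,N\}$, w.o.p. every system satisfies*
$$H(t,x)-H(0,x)\le j(\tfrac12)t+N^{0.45}.$$

For $H^\sigma$ with $w=j'(\sigma)$, the main term in (i) is exactly the mean. The one-sided bound therefore gives
$$\mathbb E\big|H^\sigma(t,x)-H^\sigma(s,y)-(t-s)\Lambda(w)\big|=O(N^{0.35}).\tag{3.1}$$
Define the centered currents
$$W_L(t)=H^\lambda(t,0)-H^\lambda(0,0)-j(\lambda)t,\qquad W_R(t)=H^\rho(t,N)-H^\rho(0,N)-j(\rho)t.$$
If $\rho=1/2$ and $t\le CN$, the same reasoning applied to (ii) gives $\mathbb E|W_R(t)|=O(N^{0.45})$.

From now on $\lambda<1/2$, so that $\alpha=a(\lambda)$ and $c=j'(\lambda)>0$. Put $u=\lceil N^{0.1}\rceil$.

**Lemma 3.2.** *W.o.p., for every integer $s$, the $\lambda$-system restarted empty at time $s$ agrees with $\eta^\lambda$ at site $1$ throughout $[s+u,s+N^{0.95}]$.*

*Proof.* By stationarity take $s=0$. Let $\eta^e,H^e$ be the system started empty, so that $\eta^e\le\eta^\lambda\le\eta^{1/2}$. Normalize the three heights to vanish at $(0,0)$.

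Fix $t\in[u,N^{0.95}]$ and put $A=H^e(t,0)-H^\lambda(t,0)$. This difference is nondecreasing in time, because the two systems are ordered and have the same left reservoir. Hence $H^\lambda\ge H^e-A$ at the left end up to time $t$. Also $H^\lambda\ge H^{1/2}$ at time zero and, by Lemma 2.1, at the right end. So Proposition 2.2 applies to $(H^e-A)\wedge H^{1/2}$, with (a) at both ends.

Since $j(1/2)>j(\lambda)$, Lemma 2.1 gives
$$H^{1/2}(t,1)\ge H^\lambda(t,1)+K+1\ge H^e(t,1)-A+K.$$
The proposition yields $H^\lambda(t,1)\ge H^e(t,1)-A$. This says that $\eta_1^\lambda(t)\le\eta_1^e(t)$. ∎

Any system dominates its own restart from the empty state. By finite speed, the right reservoir does not affect site $1$ of that restart for a time $o(N)$. Thus w.o.p. every system with entry rate $\alpha$ has $\eta_1\ge\eta_1^\lambda$ after time $u$. Consequently, for all $t$,
$$H(t,0)-H(0,0)\le j(\lambda)t+W_L(t)+Cu.\tag{3.2}$$
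For every system with exit rate $\beta$ and each given $t\le CN$, we also have
$$H(t,N)-H(0,N)\le j(\rho)t+W_R(t)+O_P(N^{0.45}).\tag{3.3}$$
This is the reflection of (3.2) if $\rho>1/2$, and follows from Lemma 3.1(ii) if $\rho=1/2$.

**Proposition 3.3.** *Let $T=N$, or let $T=N^2$ and $\rho>1/2$. Then $T^{-1/2}(W_L(T\cdot),W_R(T\cdot))$ converges in law, locally uniformly, to two independent Brownian motions with variance rates $v(\lambda)$ and $v(\rho)$.*

*Proof.* Take $\ell=\lfloor N^{0.9}\rfloor$ and $L=\ell/c$. Then
$$W_L(L)=\sum_{x\le\ell}(\eta^\lambda_x(L)-\lambda)+R,\qquad R=H^\lambda(L,\ell)-H^\lambda(0,0)-L\Lambda(c).$$
By (3.1) and Lemma 2.1,
$$\|R\|_4\le\|R\|_1^{1/7}\|R\|_8^{6/7}=o(\sqrt L).$$
So $W_L(L)$ has variance asymptotic to $\lambda(1-\lambda)\ell=v(\lambda)L$, and fourth moment $O(L^2)$.

Divide time into blocks of length $L$ separated by gaps of length $u+1$. By Lemma 3.2 and finite speed, the increment of $W_L$ on a block equals, w.o.p., a function of the clocks in that block and the preceding gap, at sites at most $N/3$. These functions are independent. The first four moments of each differ from those of the true increment by $O(N^{-p})$ for every $p$. The invariance principle for triangular arrays applies to them.

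The increments on the gaps are likewise w.o.p. equal to independent variables, with total variance $O(TuN^{2\varepsilon}/L)=o(T)$. Oscillations within blocks and gaps are $o(\sqrt T)$ by Lemma 2.1. This proves the assertion for $W_L$.

If $\rho>1/2$, the reflected argument treats $W_R$ using only clocks at sites at least $2N/3$, which gives independence. If $\rho=1/2$ and $T=N$, apply $\mathbb E|W_R(t)|=O(N^{0.45})$ on a grid of mesh $N^{0.99}$, and Lemma 2.1 between grid points. ∎

## 4. Proof of Theorem 1.1

We use three systems $\eta^0\le\eta^1\le\eta^2$:

- $\eta^0$ has rates $(\alpha,\beta)$ and starts empty, with $H^0(0,x)=0$;
- $\eta^1$ has rates $(\alpha,\beta)$ and starts full, with $H^1(0,x)=-x$;
- $\eta^2$ has rates $(\infty,\beta)$ and starts full, with $H^2(0,x)=-x$.

Normalize $H^\lambda(0,0)=0$, and $H^\sigma(0,N)=-N$ for $\sigma\ge\rho$. By (M2),
$$H^2\ge H^\sigma\qquad(\rho\le\sigma<1).\tag{4.1}$$

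**Lemma 4.1.** *For each $C$, w.o.p. $H^0\ge H^\lambda-O(u)$ everywhere up to time $CN$.*

*Proof.* If $\beta\ge b(\lambda)$, this follows from (M2). Otherwise $\beta=b(\sigma)$ for some $\sigma\in(\lambda,\rho]$, and $j(\sigma)>j(\lambda)$. It suffices to show that a bound $H^0\ge H^\lambda-k$ at a deterministic time $s$ loses at most $u$ during $[s,s+(\sigma-\lambda)N]$.

For this proof, normalize $H^\sigma(s,N)=H^\lambda(s,N)$. For $t$ in the interval put
$$B=K+1+\max_{s\le r\le t}(H^\sigma-H^\lambda)(r,N).$$
During $[s,t]$, the height $H^\sigma-B$ is at least $K+1$ below $H^\lambda$ at the right end. By Lemma 2.1 it is at least $K+1$ above $H^\lambda$ at the left end. Proposition 2.2, with (c) at both ends, gives
$$H^0+k\ge H^\lambda\wedge(H^\sigma-B)-K\quad\text{at time }t.$$

The difference $H^\sigma-H^\lambda$ is nonincreasing in $x$ and has positive drift in time. By Lemma 2.1 it is at least $B-u/2$ everywhere at time $t$. The claim follows. ∎

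Put $t=\tau_*N+\theta\kappa\sqrt N$ and $s_*=N/c$, and define
$$\Delta=(j(\rho)-j(\lambda))t-(1-2\lambda)N+W_R(t)-W_L(t-s_*)+W_L(s_*).$$
Proposition 3.3 gives
$$\frac{\Delta}{(j(\rho)-j(\lambda))\kappa\sqrt N}\Rightarrow\mathcal N(\theta,1).\tag{4.2}$$
We show that the sign of $\Delta$ decides whether the process has mixed. We use the identities
$$s_*\Lambda(c)=j(\lambda)s_*-\lambda N,\qquad s_*\Lambda(-c)=j(\lambda)s_*+(1-\lambda)N.$$

*Upper bound.* The function $A(s)=H^0(s,0)-H^1(s,0)$ is nondecreasing, and $H^1(t,\cdot)\le H^0(t,\cdot)-A(t)$. Apply Proposition 2.2 to $H^1$ and $(H^0-A(t))\wedge H^2$, with (a) on the left and (b) on the right. Suppose that
$$H^2(t,N)\ge H^0(t,N)-A(t)+K.\tag{4.3}$$
Since $H^2-H^0$ is nonincreasing in $x$, the same inequality then holds at every $x$. The proposition gives $H^1(t,\cdot)=H^0(t,\cdot)-A(t)$, that is, $\eta^1(t)=\eta^0(t)$.

By Lemmas 4.1 and 3.1(i),
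$$A(t)\ge A(s_*)\ge H^\lambda(s_*,0)+N-s_*\Lambda(-c)-O(N^{0.35})=\lambda N+W_L(s_*)-O(N^{0.35}).$$
By Lemma 3.1(i) and (3.2),
$$H^0(t,N)\le H^0(t-s_*,0)+s_*\Lambda(c)+N^{0.35}\le j(\lambda)t-\lambda N+W_L(t-s_*)+O(N^{0.35}).$$
By (4.1), $H^2(t,N)\ge-N+j(\rho)t+W_R(t)$.

These three bounds show that, w.o.p., $\Delta\ge N^{0.4}$ implies (4.3). Every copy of the process lies between $\eta^0$ and $\eta^1$. Hence
$$d_N(t)\le\mathbb P(\Delta<N^{0.4})+o(1).\tag{4.4}$$

*Lower bound.* Let $M=K+1+\max_{s\le t}(H^0-H^2)(s,0)$. We claim that
$$M\le\lambda N+W_L(s_*)+O_P(N^{0.41}).\tag{4.5}$$
We bound $H^0$ by (3.2), and $H^2$ by (4.1) with $\sigma=1-\lambda+\zeta$. The latter is allowed for small $\zeta$ because $1-\lambda>\rho$. We have
$$\mathbb EH^\sigma(s,0)=j(\lambda)s-\lambda N+c\zeta(s_*-s)-(1-q)\zeta^2s.$$

For $|s-s_*|\le N^{0.8}$ take $\zeta=0$. Then (3.1) at time $s_*$ and Lemma 2.1 give the bound (4.5) for these $s$. For the other $s$ take $\zeta=\pm\varepsilon_0N^{-0.2}$, with the sign of $s_*-s$ and with $\varepsilon_0$ small. The last two terms then sum to at least a positive multiple of $N^{0.6}$, which exceeds the fluctuations allowed by Lemma 2.1. This proves (4.5).

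Proposition 2.2, with (c) on the left and (b) on the right, gives
$$H^1\ge(H^0-M)\wedge H^2-K\quad\text{up to time }t.\tag{4.6}$$
Let $n=\lfloor N^{0.6}\rfloor$, and let $S(\eta)$ count the particles on the last $n$ sites. By Lemma 4.1, (3.1), (4.1) and Lemma 2.1,
$$H^0(t,N-n)\ge j(\lambda)t-\lambda N+W_L(t-s_*)+\lambda n-O_P(N^{0.35}),$$
$$H^2(t,N-n)\ge-N+j(\rho)t+W_R(t)+\rho n-O_P(N^{0.35}).$$
Insert these and (4.5) in (4.6), and bound $H^1(t,N)$ from above by (3.3). We obtain
$$S(\eta^1(t))=H^1(t,N-n)-H^1(t,N)\ge\min\{\lambda n-\Delta,\ \rho n\}-O_P(N^{0.45}).\tag{4.7}$$

We compare this with the stationary law. At time $t'=2\tau_*N$, the upper bound already proved shows that the law of $\eta^0(t')$ is within $o(1)$ of $\pi_N$. Lemma 3.1(i), (3.2) and (3.1) give
$$H^0(t',N-n)\le H^\lambda(t',N-n)+O_P(N^{0.35}).$$
Together with Lemma 4.1, this shows that $S\le\lambda n+O_P(N^{0.35})$ under $\pi_N$.

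Testing the event $\{S\ge\lambda n+N^{0.48}\}$ and using (4.7), we get
$$d_N(t)\ge\mathbb P(\Delta\le-2N^{0.48})-o(1).$$
With (4.2) and (4.4), this proves the theorem. ∎

*Proof of Corollary 1.2.* The case $\tau>\tau_*$ follows from the theorem. Let $\tau<\tau_*$. By (3.3), Lemma 4.1 and (4.5), w.h.p. $H^2\le H^0-M-K$ at time $\tau N$ on any fixed number of bonds near $N$. On these bonds the exact part of Proposition 2.2 gives $H^1\ge H^2$, while (M2) gives $H^1\le H^2$. So $\eta^1=\eta^2$ near $N$.

The system $\eta^2$ dominates the half-line process started full. It is dominated by its own restart from the full state at time $\tau N-u$. By finite speed, the local laws of both bounds tend to $\mu$. ∎

## 5. Proof of Theorem 1.3

Now $\alpha=a(\lambda)$, $\beta=b(\rho)$ and $j(\lambda)=j(\rho)$. The $\lambda$-system is in the low density phase and the $\rho$-system is in the high density phase. By Section 4 we can choose $t_0=CN$ so that, in each of them, all initial states coalesce within time $t_0$ w.h.p.

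Let $H$ be the height of the given process. Start a $\lambda$-system $H^-$ and a $\rho$-system $H^+$ from the same height function as $H$. Then $\eta^-\le\eta\le\eta^+$, and w.h.p. $(\eta^-,\eta^+)=(\eta^\lambda,\eta^\rho)$ from time $t_0$ on. The processes
$$A(t)=H^-(t,0)-H(t,0),\qquad B(t)=H^+(t,N)-H(t,N)$$
are nondecreasing. The first can increase only when $\eta_1\ne\eta_1^-$, and the second only when $\eta_N\ne\eta_N^+$. Put $Y(t)=|\eta^+(t)|-|\eta(t)|$.

**Proposition 5.1.** *W.o.p. the following holds at all times $t$. Number the discrepancies between $\eta^-$ and $\eta^+$ by $1,2,\dots$ from the left. Those numbered at most $Y(t)-K$ are vacant in $\eta(t)$, and those numbered above $Y(t)+K$ are occupied.*

*Proof.* Fix $t$, and put $G^-=H^--A(t)$ and $G^+=H^+-B(t)$. The order of the configurations gives $H\le G^-\wedge G^+$ at time $t$. Since $A$ and $B$ are nonnegative and nondecreasing, Proposition 2.2 applies with (a) at both ends.

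Thus, at time $t$, $H=G^-$ where $G^--G^+\le-K$, and $H=G^+$ where $G^--G^+\ge K$. Finally, $G^--G^+$ equals $-Y(t)$ at $x=0$ and increases by one at each discrepancy. ∎

By Hoeffding's inequality, w.o.p. every interval of $C'K$ sites contains more than $2K$ discrepancies of $(\eta^\lambda,\eta^\rho)$, for a suitable $C'$. This gives the pathwise statement in Remark 1.4.

*Proof of part* (i). Conservation of particles gives, w.h.p., for $t_0\le s\le t$,
$$(\rho-\lambda)N\,(X(t)-X(s))=\big[W_R-W_L+A-B\big]_s^t.\tag{5.1}$$
By Lemma 2.1, $X=Y/((\rho-\lambda)N)+o(1)$ uniformly, and $X$ stays within $o(1)$ of $[0,1]$. By Proposition 5.1, $A$ increases only when $X=o(1)$, and $B$ only when $X=1-o(1)$.

By Proposition 3.3, the rescaled driving term converges to a Brownian motion with variance rate $2v(\lambda)/(1-2\lambda)^2=2\mathsf D$. It is asymptotically independent of $X(t_0)$, since its block increments are functions of later clocks.

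Between alternating visits to the two ends, the one-sided Skorokhod formula solves (5.1) up to $o(N)$. The number of alternations is tight, because the driving term has a continuous limit. The limit of $X$ is therefore the two-sided reflection of that Brownian motion. ∎

In particular, under $\pi_N$ the variable $X$ is asymptotically uniform, since every subsequential limit is invariant for the diffusion.

Part (ii) requires two more facts: a local limit theorem for the number of particles, and loss of memory inside the shock. Fix $\tau>0$ and put
$$t=\tau N^2,\qquad t_2=t-K^2N.$$
Let $\mathcal G$ denote the clocks after time $t_2-t_0$. Pass to a subsequence along which $X(t)\Rightarrow\chi$. The density $p$ of $\chi$ is a mixture of the transition densities $p_\tau(x,\cdot)$ of the diffusion, so it is bounded and continuous.

**Lemma 5.2.** *The law of $(\mathcal G,|\eta(t_2)|)$ is within $o(1)$, in total variation, of the law of $(\mathcal G,\lfloor\rho N-(\rho-\lambda)N\chi\rfloor)$ with $\chi$ independent of $\mathcal G$.*

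*Proof.* The main step is to show that shifting $|\eta(t_2)|$ by a small multiple of $N$ barely changes this joint law.

Fix $\varepsilon>0$ and an integer $k$. Put $T_i=t_2-\varepsilon N^2(1-i/k)$ for $0\le i\le k$. By part (i), $A$ and $B$ are constant on $[T_0,t_2]$ outside an event whose limiting probability tends to zero with $\varepsilon$. When they are constant, w.h.p.
$$|\eta(t_2)|=|\eta(T_0)|-\big[H^\rho(\cdot,N)\big]_{T_0}^{t_2}+\sum_{i=1}^kZ_i.\tag{5.2}$$
Here $Z_i$ is the flow at the left end during $[T_{i-1},T_i]$ for the $\lambda$-system restarted empty at time $T_{i-1}-t_0$.

The interval $I_i=[T_{i-1},T_i-t_0]$ has length $T\sim\varepsilon N^2/k$. Represent the rings of the rate $\alpha$ clock in $I_i$ as the first $n_i$ terms of an i.i.d. uniform sequence, where $n_i$ is Poisson with mean $\alpha T$. Let $\mathcal F$ contain all the randomness except $n_1,\dots,n_k$; in particular it contains $\mathcal G$.

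By the reflection of Lemma 3.2 and finite speed, the first two terms on the right of (5.2) agree w.h.p. with an $\mathcal F$-measurable variable. Also $Z_i=g_i(n_i)$ for an $\mathcal F$-measurable function $g_i$. By (M2), its increments are $0$ or $1$.

We bound the mean increment from below. Consider the expected flow at the left end during $[0,s]$, as a function of the entry rate, the exit rate and the density of a Bernoulli initial state. It is nondecreasing in the second variable and nonincreasing in the third. Along the curve $(a(\sigma),b(\sigma),\sigma)$ it equals $j(\sigma)s$. Its derivative in the entry rate at $\sigma=\lambda$ is therefore at least $p_1s$, where $p_1=j'(\lambda)/a'(\lambda)>0$.

By Russo's formula for Poisson processes, this derivative is $s$ times the mean effect of one extra ring at a uniform time. Since the restarted system is w.h.p. stationary from time $T_{i-1}$ on,
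$$\mathbb E[g_i(n_i+1)-g_i(n_i)]\ge p_1-o(1).$$

Choose $R$ so that the window $|n-\alpha T|\le R\sqrt T$ has probability at least $1-p_1/4$. On this window the Poisson probabilities are of order $T^{-1/2}$. So the increase of $g_i$ across the window has mean at least a constant times $\sqrt T$, and it never exceeds $3R\sqrt T$. Moreover, $g_i$ takes every intermediate integer value.

Hence there is $p_2>0$, independent of $\varepsilon$ and $k$, with the following property. With probability at least $p_2$, the conditional law of $Z_i$ given $\mathcal F$ dominates $p_2$ times the uniform law on an integer interval of length at least $p_2\sqrt T$.

For even $i$ the functions $g_i$ use disjoint clocks. Therefore, except with probability $(1-p_2^2)^{\lfloor k/2\rfloor}$, the sum in (5.2) contains a conditionally independent uniform summand of this length. Taking $\varepsilon$ small and $k$ large shows that shifts by at most $rN$ change the law of $(\mathcal G,|\eta(t_2)|)$ by an amount that vanishes as $N\to\infty$ and then $r\to0$.

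We may thus add to $|\eta(t_2)|$ an independent uniform integer in $[0,rN]$. After this smoothing, $|\eta(t_2)|$ can be replaced by $|\eta(t_2-t_0)|$, which differs from it by $o_P(N)$ and is independent of $\mathcal G$. For the smoothed variables, weak convergence implies convergence in total variation. Let $r\to0$. ∎

**Lemma 5.3.** *There is a $\mathcal G$-measurable map $F$ from integers to configurations, not depending on the initial law, such that $\eta(t)=F(|\eta(t_2)|)$ w.h.p.*

*Proof.* On $[t_2,t]$, the pair $(\eta^\lambda,\eta^\rho)$ agrees w.h.p. with a $\mathcal G$-measurable pair, obtained by restarting from the empty and full states at time $t_2-t_0$. So $m=Y(t_2)$ is determined by $\mathcal G$ and $|\eta(t_2)|$.

Label the discrepancies by their numbers at time $t_2$. W.h.p. $m$ is at distance at least $N^{0.9}$ from the first and last labels. Then the labels near $m$ remain in the system until time $t$, and $A,B$ stay constant. By Proposition 5.1, only the $2K$ labels in $(m-K,m+K]$ have undetermined occupation. Exactly $K$ of them are occupied, and no particle crosses the ends of this window. Their occupations form a closed ASEP in which a bond is active while its two discrepancies are adjacent.

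If $q=0$, Remark 2.3 finishes the proof. For $q>0$, call $m$ *good* if this closed process has the same state at time $t$ for all initial states with $K$ particles. Goodness is determined by $\mathcal G$, and it defines $F$ for good $m$. By Lemma 5.2 and boundedness of $p$, it suffices to show that the expected number of bad $m$ in the range above is $o(N)$.

Divide $[t_2,t]$ into $K^2$ periods of length $N$. We first show that almost every bond is active for a unit time in each period. Let $g=(\log N)^{1/4}$. At a given time, the expected number of consecutive discrepancies more than $g$ apart is $O(Ne^{-c_1g})$. Indeed, between them two Bernoulli sequences of different densities agree. By Markov's inequality, all but an expected $O(Ne^{-c_1g})$ pairs are within distance $g$ at one third or more of the even integer times in a given period.

At each such time, a prescribed sequence of at most $g^2$ right jumps sorts the intervening sites and makes the pair adjacent. With conditional probability at least $e^{-Cg^3}=N^{-o(1)}$, this happens within unit time and the pair then stays adjacent for a unit time. W.o.p. one of these attempts succeeds. Consequently, apart from an expected
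$$O(K^3Ne^{-c_1g})=o(N)$$
values of $m$, every bond of the window is active for a unit time in every period.

Condition on the pair and fix such an $m$. Let $h_k\ge h'_k$, $0\le k\le2K$, count the occupied labels among the first $k$ of the window, starting from the two extreme states. All other initial states lie between these. Following the exponential transform used by Labbé and Lacoin (2019), put
$$y_k=q^{k/2}\,\mathbb E\big(q^{-h_k}-q^{-h'_k}\big).$$
Checking the four states of a bond gives
$$\dot y_k=\mathbf 1_{\{k\text{ active}\}}\big(\sqrt q\,(y_{k-1}+y_{k+1})-(1+q)y_k\big),\qquad y_0=y_{2K}=0.$$

Thus $\max_ky_k$ is nonincreasing. In each period it is multiplied by at most
$$\vartheta+(1-\vartheta)e^{-(1+q)}<1,\qquad \vartheta=\frac{2\sqrt q}{1+q}.$$
Initially it is at most $q^{-K}$, and $\mathbb P(h_k\ne h'_k)\le Cq^{-K}y_k$. After $K^2$ periods the extreme states have therefore coalesced w.o.p., so $m$ is good. ∎

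*Proof of part* (ii). Apply Lemmas 5.2 and 5.3 to an arbitrary sequence of initial states, and to $\pi_N$, for which $p\equiv1$. The map $F$ is the same in both cases. Since every subsequence has a further subsequence to which the lemmas apply,
$$\limsup_{N\to\infty} d_N(\tau N^2)\le\sup_x\frac12\int_0^1|p_\tau(x,y)-1|\,dy.$$
Here
$$p_\tau(x,y)=\tfrac12\big(f(y-x)+f(y+x)\big),\qquad f(y)=1+2\sum_{k\ge1}e^{-\mathsf D\pi^2k^2\tau}\cos(\pi ky).$$
By convexity the supremum is attained at $x=0$, where it equals the stated limit.

For the lower bound, start from $\pi_N$ conditioned on $X\le\varepsilon$. By part (i), $X(\tau N^2)$ has limiting density $\varepsilon^{-1}\int_0^\varepsilon p_\tau(x,\cdot)\,dx$. Total variation distance is lower semicontinuous under weak convergence. Letting $\varepsilon\to0$ completes the proof. ∎

## Appendix A. Proof of Lemma 3.1

Let $V_y$ be the height of ASEP on $\mathbb Z$ started with exactly the sites $\le y$ occupied, so that $V_y(0,x)=(y-x)_+$. We first show that for fixed $\varepsilon>0$ and $w_0<1-q$, w.o.p.
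$$V_0(t,z)\le t\Lambda(z/t)+(1+t)^{1/3}N^\varepsilon\qquad(|z|\le w_0t,\ t\le CN).\tag{A.1}$$
By particle-hole symmetry we may take $z\ge0$.

For $q=0$, the event $V_0(t,z)\ge k$ says that an exponential last passage time on a $k\times(k+z)$ rectangle is at most $t$. This time is distributed as the largest Laguerre eigenvalue (Johansson, 2000). For bounded $z/k$, it falls $rk^{1/3}$ below $(\sqrt k+\sqrt{k+z})^2$ with probability at most $Ce^{-r^3/C}$ (Ledoux and Rider, 2010). This gives (A.1).

For $q>0$, Borodin and Olshanski (2017) prove that
$$\mathbb E\prod_{i\ge0}\frac1{1+\zeta q^{V_0(t,z)+i}}=\mathbb E\prod_{n\in\mathcal Z}\frac1{1+\zeta q^n},\qquad\zeta>0.$$
Here $\mathcal Z\subset\mathbb Z_{\ge0}$ is a discrete Laguerre ensemble whose law depends only on $z$ and $(1-q)t$. Taking $\zeta=q^{1/2-k}$ and letting $q\to0$ identifies $\min\mathcal Z$ in law with the TASEP height at time $(1-q)t$. Taking $\zeta=q^{-k}$ then gives
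$$\mathbb P(V_0(t,z)\ge k)\le C\,\mathbb P(\min\mathcal Z\ge k-K)+Cq^K.$$
So (A.1) holds for every $q$.

*Proof of* (i). Consider the segment from $(s,y)$ to $(t,x)$. Its parts within distance $N^{0.1}$ of an end contribute $O(N^{0.1})$. Divide the rest into $O(\log N)$ pieces with endpoints on lattice bonds. Choose them so that a piece starting at distance $d$ from the nearer end lasts at most a small constant times $d$.

At the start $(s',y')$ of a piece, $H(s',\cdot)-H(s',y')\le(y'-\cdot)_+$. By finite speed, the reservoirs do not affect the end of the piece. Apply (M2) and (A.1) to each piece, and add.

*Proof of* (ii). By symmetry take $x=0$. Here we need longer steps than finite speed allows. We claim that if
$$N^{0.1}\le d\le N^{0.71},\qquad \tfrac13d^{1.2}\le s\le d^{1.2},\qquad |z-d|\le d^{0.9},$$
then w.o.p. every system satisfies
$$H(s,z)-H(0,d)\le V_d(s,z)+K.\tag{A.2}$$

Let $V^+$ be the height on the half-line with entry rate $\infty$, started from $V_d(0,\cdot)$. By (M2) and finite speed, it suffices to prove $V^+(s,z)\le V_d(s,z)+K$. The configuration of $V^+$ dominates that of $V_0$ on the half-line.

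Write $\widehat V_y(r,x)=V_y(r,x)+(x-y)/2-j(\frac12)r$. By (A.1), for all $r\le s$,
$$\widehat V_0(r,0)\le d^{0.7},\qquad \widehat V_d(s,z)\le d^{0.7}.$$
In the other direction, $V_y$ dominates the stationary height of density $1/2-\zeta$ that vanishes at $(0,y)$. Lemma 2.1, applied on a much longer interval, gives
$$\widehat V_y(r,x)\ge\zeta(x-y)-(1-q)\zeta^2r-N^\varepsilon(1+r+|x-y|)^{1/2}.$$
With $\zeta=\pm d/(4s)$ this yields, for all $r\le s$,
$$\widehat V_d(r,0)\ge d^{0.8}/20,\qquad \widehat V_0(s,z)\ge d^{0.8}/20.$$

Thus $V_0+\lfloor d/2\rfloor$ stays below $V_d$ at the left end, and exceeds $V_d+K$ at $(s,z)$. Proposition 2.2 and Remark 2.3 give
$$V_d\ge(V_0+\lfloor d/2\rfloor)\wedge V^+-K.$$
At $(s,z)$ the minimum must therefore be attained by $V^+$. This proves (A.2).

Finally, join $(0,0)$ to $(t,0)$ by the path $d(r)=N^{-0.3}\min(r,t-r)$. The parts with $d(r)\le2N^{0.1}$ last $O(N^{0.4})$ and contribute $O(N^{0.4})$. Divide the rest into steps allowed by (A.2), rounding positions to integers. Apply (A.1) to each step, using
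$$\Lambda(w)=j(\tfrac12)-\frac w2+\frac{w^2}{4(1-q)}.$$
The linear terms telescope, and the quadratic terms sum to $O(N^{0.4})$. The error terms, including those from rounding, sum to at most
$$CN^\varepsilon\int_0^{CN}(N^{-0.3}r)^{-0.8}\,dr=O(N^{0.44+\varepsilon}).$$
This proves (ii). ∎
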